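# The elliptic Harnack inequality is stable for jump processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barlow and Murugan proved that the elliptic Harnack inequality for symmetric diffusions is stable under bounded perturbations. We prove the same for symmetric jump processes, and more generally for every regular Dirichlet form without killing on a proper geodesic space. We assume nothing about volume growth, capacities, exit times or the size of the jump measure. We deduce stability for random walks of unbounded range, and we show that stability can fail on ultrametric spaces.

## 1. Introduction

Let $(M,d)$ be a proper metric space (closed balls are compact), and let $\mu$ be a Radon measure with full support. Let $(\mathcal E,\mathcal F)$ be a regular symmetric Dirichlet form on $L^2(\mu)$ without killing part:
$$\mathcal E(u,v)=\int d\Gamma(u,v)+\frac12\iint (u(x)-u(y))(v(x)-v(y))\,J(dx,dy).$$
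Here $\Gamma$ is the energy measure of the strongly local part, so pure jump forms have $\Gamma=0$. Let $X$ be the associated Hunt process, and let $\tau_U=\inf\{t\ge0:X_t\notin U\}$.

A function $u$ on $M$ is *harmonic* in an open set if, for each relatively compact open subset $U$, the process $u(X_{t\wedge\tau_U})$ is a uniformly integrable martingale for q.e. starting point. For $R_0\in(0,\infty]$, the *elliptic Harnack inequality* $\mathrm{EHI}(R_0)$ says that there are $\delta_0\in(0,1)$ and $C_H$ with
$$\operatorname*{ess\,sup}_{B(x,\delta_0r)}u\le C_H\operatorname*{ess\,inf}_{B(x,\delta_0r)}u$$
whenever $r<R_0$, $u\ge0$ on $M$, and $u$ is harmonic in $B(x,r)$.

A second such form $(\mathcal E',\mathcal F)$ is a *bounded perturbation* of $\mathcal E$ if, for some $\Lambda\ge1$,
$$\Lambda^{-1}J\le J'\le\Lambda J,\qquad \Lambda^{-1}\Gamma(u,u)\le\Gamma'(u,u)\le\Lambda\Gamma(u,u)\quad(u\in\mathcal F).$$
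The stability problem asks whether EHI passes from $\mathcal E$ to $\mathcal E'$.

### Previous results

For diffusions ($J=0$), the problem was solved by Barlow and Murugan [BM], after work of Bass [Ba]. Barlow, Chen and Murugan [BCM] extended the solution to all proper geodesic spaces and all complete doubling spaces.

For jump processes, the known results are conditional.

- Chen, Kumagai and Wang [CKW1] give a stable characterization of EHI. They assume volume doubling, reverse doubling, Green functions, regular power-type scaling of capacities, and a two-sided pointwise estimate of $J$ of stable-like form. They point out that path continuity is crucial in [BM].
- The stronger parabolic Harnack inequality is stable when there is a scale function of regular growth [CKW2]. Malmquist [M1] extended this to spaces with atoms. Murugan [Mu] recently simplified the related characterization of heat kernel estimates.
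- The papers [HY, CY] give sufficient conditions for weak and strong elliptic inequalities, again with doubling and a scale function.
- Malmquist [M2] gives criteria for isotropic unimodal Lévy processes. They cover bounded perturbations, within that class, of geometric stable and related processes.

To my knowledge the general problem was open even on $\mathbb R^d$.

### New results

**Theorem 1.** *Let $M$ be a proper geodesic space. If $\mathcal E$ satisfies $\mathrm{EHI}(R_0)$, then so does every bounded perturbation $\mathcal E'$. The constants depend only on $\delta_0$, $C_H$ and $\Lambda$.*

For example, any symmetric pure jump Lévy process that satisfies EHI passes it on to all comparable symmetric jump measures, whether or not they are translation invariant.

**Corollary 2.** *Let $V$ be an infinite connected graph with its graph metric. Let $c(x,y)\ge0$ be symmetric conductances of arbitrary range, with $0<c(x):=\sum_yc(x,y)<\infty$. Suppose that $c(x,y)\ge p_0c(x)$ for all neighbours $x\sim y$, where $p_0>0$. If the random walk with conductances $c$ satisfies EHI, then so does the walk with any symmetric $c'\asymp c$.*

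**Theorem 3.** *There is a proper ultrametric space without atoms that carries a pure jump form satisfying $\mathrm{EHI}(\infty)$ and a bounded perturbation that does not.*

So the geodesic hypothesis cannot simply be dropped. A diffusion example with an irregular metric appears in [BCM]. We do not settle the case of disconnected doubling spaces.

### Method

Our bound on exit laws can be described by an auxiliary ultrametric space, which resembles the one in [M1]. On the auxiliary space the motion consists of independent *refreshings*, with one Poisson clock for each level, so its laws are explicit mixtures.

The trouble is the lack of a scale function: a typical jump may cross arbitrarily many scales. We put the ultrametric levels on the shells around a point and read the clock rates from capacities. We then show that the true exit laws are dominated by those of the refreshing model (Lemma 7). The exact recursion of the model replaces the usual tail estimate on $J$, and we iterate once per expected refreshing instead of once per scale.

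The analytic steps adapt De Giorgi's truncation, hole filling, the pointwise iteration of Kilpeläinen and Malý [KM], and Moser's logarithmic estimate in a form suggested by the Donsker–Varadhan variational formula.

## 2. Preliminaries

In Sections 2–7 the hypotheses of Theorem 1 hold, and $M$ has more than one point. Primed objects refer to $\mathcal E'$. Constants depend only on $\delta_0,C_H,\Lambda$. We write $A\lesssim B$ for $A\le CB$, and $A\lesssim_\kappa B$ for $A\le(2\kappa)^CB$, where $\kappa\ge1$. We abbreviate $\mathcal E(v)=\mathcal E(v,v)$.

If $M$ is bounded, replace $R_0$ by $\min(R_0,\operatorname{diam}M/4)$. Larger radii are recovered at the end by a Harnack chain of bounded length. All balls below have radius less than $R_0$.

Indicators of invariant sets are harmonic, so EHI and connectedness make $\mathcal E$ irreducible. Hence the parts of $\mathcal E$ and $\mathcal E'$ on our balls are transient, and exit times are finite. Put $P_Uv(x)=\mathbb E_xv(X_{\tau_U})$. Then $P_U1=1$.

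Apply EHI to $P_Bv$ for a countable dense family of balls $B$ and of functions $0\le v\in\mathcal F\cap C_c$. After one properly exceptional set is discarded, the exit laws from $B$ at any two points of $\delta_0B$ are comparable. We evaluate functions only outside this set. By the strong Markov property, every $P_Uv$ with $v\ge0$ then satisfies Harnack's inequality pointwise, and exit laws from open sets charge no polar set. Chaining gives the following.

**(H)** Let $v\ge0$. Suppose a unit-speed path of length at most $R$ has distance $\gtrsim s+t$ from $U^c$ at time $t$. Then the values of $P_Uv$ near its two endpoints are $\asymp_{R/s}$ each other.

Let $\mathcal A$ be the algebra of bounded, compactly supported, quasi-continuous elements of $\mathcal F$. Let $\mathcal A_U$ consist of those that vanish q.e. off $U$. A function $w\in\mathcal A+\mathbb R$ is *subharmonic* in $U$ if $\mathcal E(w,v)\le0$ for all $0\le v\in\mathcal A_U$. Superharmonicity is the reverse inequality. We use the following standard facts [FOT, CF]. Throughout, $D$ is a ball.

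**(F1)** For nearly Borel $U\subset D$ and $v\in\mathcal A+\mathbb R$, the function $v-P_Uv$ is the $\mathcal E$-orthogonal projection of $v$ onto $\mathcal A_U$. If $w$ is subharmonic in an open set $U\subset D$, then $w\le P_Uw$, and $(w-t)_+$ is subharmonic in $U$.

**(F2)** Both $\mathcal E(\sup_iv_i)$ and $\mathcal E((\sum_iv_i^2)^{1/2})$ are at most $\sum_i\mathcal E(v_i)$. The measure $\Gamma$ obeys the chain rule, and $\Gamma(v,v)$ vanishes on each level set of $v$.

**(F3)** For $u\in\mathcal A+\mathbb R$ with $\inf u>0$ and $v\in\mathcal A$, we have $\mathcal E(v)-\mathcal E(u,v^2/u)=\mathcal E^u(v/u)$, where
$$\mathcal E^u(f)=\int u^2d\Gamma(f,f)+\frac12\iint u(x)u(y)(f(x)-f(y))^2J(dx,dy).$$

**(F4)** A *potential* in $D$ is a function $h\in\mathcal A_D$ that is superharmonic in $D$. It satisfies $\mathcal E(h,v)=\int v\,d\nu$ on $\mathcal A_D$ for a measure $\nu$. We write $h=G_D\nu$ and $|\nu|=\nu(D)$. A minimum of two potentials is a potential. Taking $u=h+\varepsilon$ in (F3) gives Hardy's inequality
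$$\int_Sv^2d\nu\le(\sup_Sh)\,\mathcal E(v)\qquad(v\in\mathcal A_D).\tag{1}$$
If $0\le\xi\le\chi\in\mathcal A_D$ and $\xi$ is excessive for the semigroup killed outside $D$, then $\xi$ is a potential and $\mathcal E(\xi)\le\mathcal E(\chi)$.

**(F5)** For bounded $v\ge0$, put $Jv(dx)=\int v(y)J(dx,dy)$. If $v$ vanishes on $D$ and $S\Subset D$, the Lévy system formula gives $G_D(1_SJv)\le P_Dv$. If $v$ vanishes near $\overline D$, it gives $G_D(Jv)=1_DP_Dv$.

**(F6)** For $A\Subset D$, let $e_A$ be the probability of hitting $A$ before leaving $D$. It is a potential, and its measure is carried by $\overline A$ and has mass $\mathcal E(e_A)=\operatorname{Cap}_D(A)$.

Integrals against a capacity $\gamma$ are Choquet integrals: $\int_Sw\,d\gamma=\int_0^\infty\gamma(S\cap\{w>t\})\,dt$. For $S\Subset D$ and bounded $w\ge0$, Maz'ya's capacitary inequality gives
$$\min\{\mathcal E(\psi):\psi\in\mathcal A_D,\ \psi\ge w\text{ q.e. on }S\}\asymp\int_Sw^2d\operatorname{Cap}_D .$$
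The minimizer is the least potential above $w$ on $S$, and its measure is carried by $\overline S$. Also, $\sum_i2^{i+1}e_{S\cap\{w>2^i\}}$ is a potential above $w$ on $S$, with mass $\lesssim\int_Sw\,d\operatorname{Cap}_D$.

## 3. Normalized capacity

With jumps, EHI does not force nearby balls to have comparable capacities. An example is $J=\nu\otimes\nu$ with $\nu$ finite and not doubling. EHI does control the Green function off the diagonal, and we normalize by that quantity.

**Lemma 4.** *Each ball $D=B(o,R)$ has a number $g_D\ge0$ with the following properties. Put $\gamma_D=g_D\operatorname{Cap}_D$, and let $D^s=\{d(o,\cdot)\le R-s\}$ for $0<s\le R/2$. Let $\psi=G_D\nu$ be a potential with $\nu$ carried by $D^s$, and let $z\in D^s$.*

*(a) If $d(z,\operatorname{supp}\nu)\ge s$, then $\psi(z)\asymp_{R/s}g_D|\nu|$.*

*(b) In all cases $P_{B(z,s)}\psi(z)\lesssim_{R/s}g_D|\nu|$.*

*(c) $\gamma_D(D^s)\lesssim_{R/s}1$.*

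*(d) Let $D_1=B(o_1,R_1)$ with $d(o,o_1)+R\le R_1$. Then $g_D\lesssim_{R_1/s}g_{D_1}$, and $\gamma_D(A)\lesssim_{R_1/s}\gamma_{D_1}(A)$ for $A\subset D^s$.*

*Proof.* We may assume $s\le R/16$. Fix $o^*$ with $d(o,o^*)=R/4$. Let $g_D$ be the mutual energy of the equilibrium measures of $B(o,R/100)$ and $B(o^*,R/100)$, each normalized to mass one.

(a) Take $y,z\in D^s$ with $d(y,z)\ge s$. Let $\sigma_y,\sigma_z$ be probability measures with bounded potentials, carried within distance $s/100$ of $y$ and $z$. Consider
$$I=\int G_D\sigma_y\,d\sigma_z=\int G_D\sigma_z\,d\sigma_y .$$
Given a target point, move whichever of $y,z$ is nearer to it along a geodesic to the target. At time $t$, its distance from the other point is at least $\max(t,s-t)$. Suppose the path also stays at distance $\gtrsim s+t$ from $D^c$. Then by (H), replacing the moved measure by any such measure near the target changes $I$ by a factor $\asymp_{R/s}1$.

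We make four moves.

1. Move the point nearer to $o$ to $o$.
2. Move the other point toward $o$ until it is within distance $R/4$ of $o$.
3. Move the point nearer to $o^*$ to $o^*$.
4. Move the remaining point to $o$.

The first two paths head toward $o$, and the last two stay within distance $R/2$ of $o$. The separation of the pair never falls below $s/8$. Hence $I\asymp_{R/s}g_D$. Splitting $\nu$ into pieces of small diameter proves (a).

(b) Let $\nu_1$ be the restriction of $\nu$ to $B(z,s/4)$. The remainder of $\nu$ is handled by (a). The function $P_{B(z,s)}G_D\nu_1$ is harmonic in $B(z,s)$ and is at most $G_D\nu_1$. Bound it by (a) near a point at distance $s/2$ from $z$, and apply (H).

(c), (d) Split $A\subset D^s$ into its parts inside and outside $B(o,R/8)$. By (a), $\gamma_D$ of each part is comparable to the probability of hitting that part before leaving $D$, starting near $o^*$ and near $o$ respectively. These probabilities are at most $1$, and they increase with the domain. Finally, $g_D\lesssim_{R_1/s} g_{D_1}$ follows from (a) and $G_D\le G_{D_1}$. ∎

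## 4. Two estimates for subharmonic functions

The first estimate is a reverse Hölder inequality for capacity. In its proof, $\mathcal E$-harmonic replacement does the job of a cutoff Sobolev inequality.

**Lemma 5.** *Let $D=B(o,R)$ and $S\subset B(o,R/8)$. Let $S^+$ be the open $R/32$-neighbourhood of $S$. If $w\ge0$ is $\mathcal E'$-subharmonic in $S^+$, then*
$$\int_Sw^2d\gamma_D\lesssim a^2\,\gamma_D(S^+),\qquad\text{where } a=\int_{B(o,R/2)}w\,d\gamma_D+P_{B(o,R/2)}w(o).$$

*Proof.* Increasing $a$ slightly, we may assume $a>0$. By (F6), there is a potential $\psi_1\ge w$ on $B(o,R/2)$ with mass $\lesssim\int_{B(o,R/2)}w\,d\operatorname{Cap}_D$. Put $W=\psi_1+w1_{B(o,R/2)^c}$, so that $W\ge w$. By Lemma 4(b) and (H),
$$P_{B(z,\ell/2)}W(z)\le A:=(2R/\ell)^Ca\qquad(z\in S^+,\ \ell\le R/32).\tag{2}$$

Write $d_S=d(\cdot,S)$ and $S_\rho=\{d_S<\rho\}$. Let $n(\rho)$ be the minimum in (F6) for the set $S_\rho$. Fix $\rho,s>0$ with $\rho+s<R/32$, and an integer $k\ge1$. Let $\psi=G_D\nu$ be the minimizer for $n(\rho+s)$. Then $\psi\le\psi_1\le W$. Put $\ell=s/(6k)$ and $\eta=2A$.

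*Step 1: choosing a shell.* For an open set $U$, let $\mathcal E_U$ be the part of $\mathcal E$ that comes from $\Gamma$ on $U$ and from pairs with at least one point in $U$. Consider the $k$ disjoint shells $\{\alpha<d_S<\alpha+3\ell\}$, where $\alpha=\rho+3i\ell$ and $0\le i<k$. One of them, which we call $U$, satisfies $\mathcal E_U(\psi)\le2\mathcal E(\psi)/k$. For this shell put
$$\Omega=\{d_S<\alpha+3\ell\},\qquad f(dx)=1_\Omega(x)\int_{d(x,y)\ge\ell}W(y)\,J(dx,dy),\qquad L=\int(\psi-\eta)_+\,df .$$

*Step 2: long jumps.* We claim that
$$L\le \mathcal E(\psi)/k+kA^2\operatorname{Cap}_D(S^+).\tag{3}$$
Let $O$ be the quasi-open set $\{\psi>\eta\}$. By the Lévy system formula, the potential in $O$ of the finite measure $f$ is
$$F(z)=\mathbb E_z\sum_{t\le\tau_O}1_\Omega(X_{t-})\,1_{\{d(X_{t-},X_t)\ge\ell\}}\,W(X_t).$$
Divide the path into successive trials. A trial starts when $X$ is next in $\overline\Omega$, say at $z$, and it ends when $X$ leaves $B(z,\ell/2)$. Every jump counted in $F$ ends a trial. By (2), each trial contributes at most $A$ in conditional expectation, and it ends in $O$ with probability at most $A/\eta=1/2$. Thus $F\le2A$, and so $F\in\mathcal A_O$.

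Since $\psi\wedge\eta$ is superharmonic in $D$,
$$L=\mathcal E(F,\psi)-\mathcal E(F,\psi\wedge\eta)\le\int F\,d\nu\le2A|\nu| .$$
Now $|\nu|=\mathcal E(\psi,e_{S^+})\le(\mathcal E(\psi)\operatorname{Cap}_D(S^+))^{1/2}$, which gives (3).

*Step 3: cutting across the shell.* Let $h=P_U\psi$. Then $h\le\psi$. Also $\mathcal E_U(h)\le\mathcal E_U(\psi)$, because $\mathcal E(h)\le\mathcal E(\psi)$ and $h=\psi$ off $U$.

By (2), $h\le A$ on $\{\alpha+\ell\le d_S\le\alpha+2\ell\}$. Therefore $(h-\eta)_+=v_0+v$, where $v_0,v\in\mathcal A$ live on $\{d_S<\alpha+\ell\}$ and $\{d_S>\alpha+2\ell\}$ respectively. Since $v_0\le(\psi-\eta)_+$ and $v\le W$, we have $-\mathcal E_U(v_0,v)\le L$. Consequently
$$\mathcal E_U(v)\le\mathcal E_U(v_0+v)+2L\le2\mathcal E(\psi)/k+2L.\tag{4}$$

*Step 4: testing.* Put $\phi=w-\eta-v$ and $\zeta=1_\Omega\phi_+$. On $S_{\rho+s}\setminus\Omega$ we have $v=(\psi-\eta)_+$, so $\phi\le0$ there. Hence $\zeta\in\mathcal A_\Omega$. Also $\zeta\le(\psi-\eta)_+$.

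The function $\phi-\zeta$ vanishes where $\zeta>0$. It is nonpositive on $S_{\rho+s}$ and at most $W$ elsewhere. So $\mathcal E'(\phi-\zeta,\zeta)\ge-\Lambda L$. Similarly, the pairs with both points outside $U$ contribute at most $\Lambda L$ to $-\mathcal E'(v,\zeta)$. Since $\mathcal E'(w,\zeta)\le0$,
$$\mathcal E'(\zeta)\le-\mathcal E'(v,\zeta)+\Lambda L\le\mathcal E'_U(v)^{1/2}\mathcal E'(\zeta)^{1/2}+2\Lambda L .$$
Thus $\mathcal E(\zeta)\lesssim\mathcal E_U(v)+L$.

On $S_\rho$ we have $w\le\zeta+\eta e_{S^+}$. By (3) and (4),
$$n(\rho)\le\frac Ck\,n(\rho+s)+\Big(\frac{kR}{s}\Big)^Ca^2\operatorname{Cap}_D(S^+),$$
with $C$ independent of $k$. Fix $k$ with $C/k<2^{-C-1}$, and iterate along $\rho_i=(1-2^{-i-1})R/32$. Since $n$ is bounded, we get $n(\rho_0)\lesssim a^2\operatorname{Cap}_D(S^+)$. Apply (F6) and multiply by $g_D$. ∎

**Lemma 6.** *Let $\Omega=B(o,R-s)$, $D=B(o,R)$ and $D_1=B(o,R_1)$, where $s\le R/2$ and $R_1\ge R+s$.*

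*(a) If $v\ge0$ is bounded and vanishes on $D$, then $g_D\,\mathcal E(1_\Omega P'_\Omega v)\lesssim_{R/s}(P_Dv(o))^2$. The same holds with $P_\Omega$ in place of $P'_\Omega$.*

*(b) If $w\ge0$ is $\mathcal E'$-subharmonic in $\Omega$, then*
$$\int_\Omega w^2d\gamma_D\lesssim_{R_1/s}\int_{D\setminus\Omega}w^2d\gamma_{D_1}+(P_Dw(o))^2 .$$

*Proof.* (a) Let $h=1_\Omega P'_\Omega v$ and $f=1_\Omega Jv$. By (F5) and (H), $G_Df\lesssim_{R/s}P_Dv(o)$ on $\Omega$. By Cauchy–Schwarz and (1),
$$\mathcal E(h)\lesssim\int h\,d(J'v)\lesssim\int_\Omega h\,e_\Omega\,df\lesssim_{R/s}P_Dv(o)\,\mathcal E(h)^{1/2}\operatorname{Cap}_D(\Omega)^{1/2}.$$
Now use Lemma 4(c). The statement for $P_\Omega$ is the case $\mathcal E'=\mathcal E$.

(b) Let $\psi\in\mathcal A_{D_1}$ be the minimizer in (F6) for the set $D\setminus\Omega$. On $\Omega$ we have
$$w\le P'_\Omega\psi+P'_\Omega(w1_{D^c}).$$
Since $\mathcal E(P'_\Omega\psi)\lesssim\mathcal E(\psi)$, the first summand is handled by Lemma 4(d) and (F6). The second is handled by (a) and (F6). ∎

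## 5. The refreshing model and local boundedness

Fix a point $x$ and a radius $r<R_0/8$. Put $B_k=B(x,2^{-k}r)$. For $k\ge0$ put
$$S_k=B_k\setminus B_{k+1},\qquad\gamma_k=\gamma_{B_{k-3}},\qquad p_k=\gamma_k(B_{k-1}\setminus B_{k+2}).$$
Let $\omega_k$ be the exit law from $B_k$ of $X$ started at $x$. By Lemma 4(a),
$$\gamma_k(A)\asymp\mathbb P_x(X\text{ hits }A\text{ before leaving }B_{k-3})\qquad(A\subset B_{k-1}\setminus B_{k+2}).\tag{5}$$
In particular $p_k\lesssim1$.

Our auxiliary space is the union of the shells, with the ultrametric $2^{-\min(k,l)}$ between distinct points of $S_k$ and $S_l$. As in [M1, §6], each level $k$ has an independent Poisson clock. We give it rate $cp_k$ and run all clocks for unit time. A particle leaving $B_k$ passes outward and is refreshed at the first level whose clock has rung. It passes all levels strictly between $l$ and $k$ with probability
$$\pi(l,k)=\exp\Big(-c\sum_{l<i<k}p_i\Big).$$
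The next lemma transfers this description to $X$.

**Lemma 7.** *For a suitable $c>0$ and all $0\le l<k$,*
$$\omega_k(A)\lesssim\pi(l,k)\,\gamma_l(A)\quad(A\subset S_l),\qquad\omega_k(A)\lesssim\pi(-1,k)\,\omega_0(A)\quad(A\subset B_0^c).$$

*Proof.* Let $A\subset B_j^c$. Then $\omega_k(A)$ is nonincreasing in $k\ge j$. For $i\ge j+4$, the strong Markov property and (H) give
$$\omega_{i-4}(A)\ge\omega_{i+2}(A)+c_1\,\omega_{i+2}(B_{i-3})\,\omega_{i-4}(A).$$
By (5), $\omega_{i+2}(B_{i-3})\gtrsim p_i$. Hence $\omega_{i+2}(A)\le e^{-c_2p_i}\omega_{i-4}(A)$.

Multiply these bounds over the indices $j+4\le i\le k-2$ in the residue class modulo $6$ with the largest sum of $p_i$. Since $p_i\lesssim1$, we obtain $\omega_k(A)\lesssim\pi(j-1,k)\,\omega_j(A)$ with $c=c_2/6$.

Taking $j=0$ gives the second claim. For the first, take $j=l+1$ and note that $\omega_{l+1}(A)\lesssim\gamma_l(A)$ by (5). ∎

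The process may wait at its starting point, so $\omega_k$ need not converge to the point mass at $x$. The next lemma deals with this.

**Lemma 8.** *Let $w\ge0$. If $w$ is $\mathcal E'$-subharmonic in an open set $U$, then $w(x)\le\Lambda^2\lim_k\omega_k(w)$ for a.e. $x\in U$. If $w$ is $\mathcal E'$-superharmonic in $U$, then $w(x)\ge\Lambda^{-2}\lim_k\omega_k(w)$ for a.e. $x\in U$. The null sets do not depend on $r$.*

*Proof.* Since $w(X_t)$ is right continuous, for q.e. $x$ the limit equals $\mathcal Qw(x):=\mathbb E_xw(X_{\tau_{\{x\}}})$. This equals $w(x)$ unless $x$ is a holding point. At a holding point, $\tau_{\{x\}}$ is exponential with some rate $\lambda(x)\in(0,\infty)$, and it is independent of the exit position.

Let $K\subset U$ be a compact set of holding points on which $\lambda$ is bounded, and let $T_t$ be the semigroup. Then $t^{-1}\int_K(1-T_t1_K)\,d\mu$ is bounded, so $1_K\in\mathcal F$. The set $K$ is closed and finely open, so $1_K$ is quasi-continuous. Condition on the first jump and use dominated convergence. For $v\in\mathcal A+\mathbb R$ this gives
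$$\mathcal E(v,1_K)=\lim_{t\to0}t^{-1}\int_K(v-T_tv)\,d\mu=\int_K\lambda\,(v-\mathcal Qv)\,d\mu .$$
Taking $v=w1_K$ and then $v=w1_{K^c}$, we get
$$\iint_{K\times K^c}w(x)\,dJ=\int_K\lambda\,(w-\mathcal Q(w1_K))\,d\mu,\qquad\iint_{K\times K^c}w(y)\,dJ=\int_K\lambda\,\mathcal Q(w1_{K^c})\,d\mu .$$
If $\mathcal E'(w,1_K)\le0$, the first quantity is at most $\Lambda^2$ times the second. So $\int_K\lambda w\,d\mu\le\Lambda^2\int_K\lambda\mathcal Qw\,d\mu$. If $\mathcal E'(w,1_K)\ge0$, we get the reverse inequality with $\Lambda^{-2}$. Since $K$ is arbitrary, the lemma follows. ∎

**Proposition 9.** *Let $w\ge0$ be $\mathcal E'$-subharmonic in an open set $U$. For a.e. $x\in U$ and all $r$ with $B(x,8r)\subset U$,*
$$w(x)\lesssim\Big(\sum_{l=0}^2\int_{S_l}w^2d\gamma_l\Big)^{1/2}+\omega_0(w).$$

*Proof.* For $t\ge0$ put $w_t=(w-t)_+$, and define
$$q_l(t)=\int_{S_l}w_t^2\,d\gamma_l,\qquad Q_k(t)=\sum_{0\le l<k}\pi(l,k)\,q_l(t),\qquad T_k=\pi(-1,k)\,\omega_0(w).$$
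These model quantities obey the exact recursions
$$Q_{k+1}=e^{-cp_k}Q_k+q_k,\qquad T_{k+1}=e^{-cp_k}T_k.\tag{6}$$
By Lemma 7, $\omega_k(w_t^21_{B_0})\lesssim Q_k(t)$ and $\omega_k(w1_{B_0^c})\lesssim T_k$.

Let $k\ge3$. By (6), each of $q_{k-3},Q_{k-3},Q_{k-2}$ is $\lesssim Q_k$, and $T_{k-3}\lesssim T_k$. Lemma 6(b), applied to $B_{k-2}\subset B_{k-3}\subset B_{k-6}$, gives
$$\int_{B_{k-2}}w_t^2\,d\gamma_k\lesssim q_{k-3}(t)+\omega_{k-3}(w_t)^2\lesssim Q_k(t)+T_k^2 .$$
For $\delta>0$ we have $w_{t+\delta}\le w_t^2/\delta$. Apply Lemma 5 to $w_{t+\delta}$, with $D=B_{k-3}$ and $S=S_k$. We obtain
$$q_k(t+\delta)\lesssim p_k\Big[\frac{(Q_k(t)+T_k^2)^2}{\delta^2}+T_k^2\Big].\tag{7}$$
Let $\delta^2$ decrease to $Q_k(t)+T_k^2$, and use $w_t\le w_{t+\delta}+\delta$. This gives also
$$q_k(t)\lesssim p_k\,(Q_k(t)+T_k^2).\tag{8}$$

Put $Y_k(t)=Q_k(t)+KT_k^2$, where $K\ge1$ is chosen below. Given $k\ge3$, let $k'$ be the first index with $\sum_{k\le i<k'}p_i\ge1$. By (6) and (8), $Y_{i+1}(t)\le(1+Cp_i)Y_i(t)$. Hence
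$$Y_i(t)\lesssim Y_k(t)\qquad(k\le i\le k').\tag{9}$$
If there is no such $k'$, then (9) holds for all $i\ge k$. Otherwise (6), (7) and (9) give
$$Y_{k'}(t+\delta)\le e^{-c}Q_k(t)+(C_1+Ke^{-2c})\,T_k^2+C_1Y_k(t)^2/\delta^2,$$
where $C_1$ does not depend on $K$. Choose $K$ with $C_1+Ke^{-2c}\le Ke^{-c}$. Then for a large constant $C_2$,
$$Y_{k'}\big(t+C_2Y_k(t)^{1/2}\big)\le e^{-c/2}\,Y_k(t).$$

Iterate this from $(k,t)=(3,0)$, stopping if $k'$ fails to exist. The levels increase to some $t_\infty\lesssim Y_3(0)^{1/2}$. By (9), $Y_k(t_\infty)\lesssim Y_3(0)$ for every $k\ge3$. Therefore
$$\omega_k(w)\le t_\infty+\omega_k(w_{t_\infty})\lesssim Y_3(0)^{1/2}.$$
Lemma 8 completes the proof. ∎

## 6. A lower bound for superharmonic functions

In this section $u\ge0$ is $\mathcal E'$-superharmonic in an open set $U$. For a ball $D\subset U$, call $0\le H\in\mathcal A$ a *comparison function in $D$* if:

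- $h:=H1_D$ is a potential in $D$;
- $H\le u$ off $D$;
- $\mathcal E(H,v)=0$ for every $v\in\mathcal A$ that vanishes on $\{H\le u\}$.

**Lemma 10.** *For every comparison function $H$ and every potential $\varphi=G_D\sigma$, the function $\xi=\sqrt{\varphi h}$ is a potential, and*
$$\int H\log_+(H/u)\,d\sigma\le\Lambda^2\,\mathcal E(\xi).$$

*Proof.* By Cauchy–Schwarz, $\xi$ is excessive in $D$. It is at most $\varphi+h$, so it is a potential by (F4). By monotone convergence we may replace $u$ by $u+\varepsilon$.

Put $\alpha=\varphi/u$, $\beta=H/u$ and $\ell=\log_+\beta\in\mathcal A_D$. Then $\xi/u=\sqrt{\alpha\beta}$. We claim that
$$\mathcal E(\varphi,H\ell)-\mathcal E(H,\varphi\ell)\le\mathcal E^u(\xi/u).\tag{10}$$

The jump integrand on the left is $u_xu_y(\alpha_x\beta_y-\alpha_y\beta_x)(\ell_x-\ell_y)$. Assume $\beta_x\ge\beta_y$, and write $a=\alpha_x\beta_y$ and $b=\alpha_y\beta_x$. If $a\le b$, the integrand is nonpositive. Otherwise put $\theta=\log(\beta_x/\beta_y)\ge\ell_x-\ell_y$. Then
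$$(a-b)\theta\le a(e^\theta-1)+b(e^{-\theta}-1)=\alpha_x\beta_x+\alpha_y\beta_y-a-b\le\big(\sqrt{\alpha_x\beta_x}-\sqrt{\alpha_y\beta_y}\big)^2 .$$

The local part on the left of (10) is carried by $\{\alpha>0,\ \beta>1\}$. There it equals $u^2\alpha\beta\,\Gamma(\log\alpha-\log\beta,\log\beta)$. This is at most
$$\tfrac14u^2\alpha\beta\,\Gamma(\log\alpha\beta,\log\alpha\beta)=u^2\,\Gamma(\sqrt{\alpha\beta},\sqrt{\alpha\beta}).$$
This proves (10).

Since $\mathcal E(H,\varphi\ell)=0$, the left side of (10) equals $\int H\ell\,d\sigma$. By (F3) for $\mathcal E'$, the right side is at most
$$\Lambda\big(\mathcal E'(\xi)-\mathcal E'(u,\xi^2/u)\big)\le\Lambda^2\mathcal E(\xi).\qquad∎$$

**Proposition 11.** *For a.e. $x\in U$ the following holds. Let $D=B(x,R)\subset U$. Let $H$ be a comparison function in $D$ that is $\mathcal E$-harmonic in $B(x,R/4)$, with $H(x)>0$. Then*
$$u(x)\gtrsim H(x)\Big(2+\frac{g_D\,\mathcal E(h)}{H(x)^2}\Big)^{-C}.$$

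*Proof.* We discard the null set of Lemma 8 for $u$, and the null sets of Proposition 9 for the functions $(t-u)_+$ with $t$ rational. Scale $u$ and $H$ so that $H(x)=1$. Use the notation of Section 5 with $r=R/8$. By (H), $c_0\le H\lesssim1$ on $\overline{B_0}$ for some constant $c_0>0$.

For $j\ge1$ put
$$I_j=\log(2+g_D\mathcal E(h))+\sum_{i<j}p_i .$$
Let $\sigma$ be the equilibrium measure of $B_{j+2}$ in $D$, normalized to mass one. Put $\varphi_0=G_D\sigma$.

*Step 1: the function $\sqrt{hP_{B_j}\varphi_0}$ has a majorant in $\mathcal A_D$ of energy $\lesssim I_j$.* Decompose
$$P_{B_j}\varphi_0=\varphi^*+\sum_{i=0}^{j-1}\varphi^i,\qquad\varphi^*=P_{B_0}\varphi_0,\qquad\varphi^i=P_{B_{i+1}}G_{B_i}\sigma .$$

By Lemma 4(b) and (H), $\mathcal E(\varphi^*)=\int\varphi^*d\sigma\lesssim g_D$. Also $\mathcal E(\varphi^*,h)\le\int h\,d\sigma\lesssim1$. For $n\in\mathbb Z$, let $v_n=\min(2^n\varphi^*,2^{-n}h)$. The mutual energy of two potentials is monotone in each of them, so
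$$\mathcal E(v_n)\lesssim\min\big(4^ng_D,\ 1,\ 4^{-n}\mathcal E(h)\big).$$
We have $\sqrt{\varphi^*h}\le2\sup_nv_n$. By (F2), this majorant has energy $\lesssim\log(2+g_D\mathcal E(h))$.

The function $\varphi^i$ vanishes off $B_i$. On $B_i\setminus B_{i+2}$, Lemma 4(a) gives $\varphi^i\le G_{B_{i-3}}\sigma\lesssim g_{B_{i-3}}$. Let $e_i$ be the equilibrium potential of this annulus in $B_{i-3}$. Then $g_{B_{i-3}}\mathcal E(e_i)\le p_i$.

On $\overline{B_{i+2}}$, (H) shows that $\varphi^i$ is comparable to a constant $m_i$. Let $\tilde e_i$ be the equilibrium potential of $B_{i+2}$ in $B_i$. By (F1), (H) and Lemma 7,
$$m_i\,\mathcal E(\tilde e_i)\lesssim\mathcal E(\varphi^i,\tilde e_i)=\int P_{B_{i+1}}\tilde e_i\,d\sigma\lesssim\omega_{i+1}(S_i)\lesssim p_i .$$
Therefore
$$\Big(h\sum_i\varphi^i\Big)^{1/2}\lesssim\Big(\sum_i\big(g_{B_{i-3}}e_i^2+m_i\tilde e_i^2\big)\Big)^{1/2}.$$
By (F2), the right side has energy $\lesssim\sum_{i<j}p_i$. This completes Step 1.

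*Step 2.* Let $A\subset D\setminus B_j$ and $T=\tau_{D\setminus A}$. The potential $P_{D\setminus A}\varphi_0$ is at most $P_{B_j}\varphi_0$. Its measure is the $\mathbb P_\sigma$-law of $X_T$, restricted to $D$. By (H), this law is comparable to the $\mathbb P_x$-law. So Lemma 10, Step 1 and (F4) give
$$\mathbb E_x\big[(H\log_+(H/u))(X_T)\big]\lesssim I_j .\tag{11}$$
The integrand is zero off $D$, because $H\le u$ there.

*Step 3.* Let $L$ be a large constant, and put $I=L+\log(2+g_D\mathcal E(h))$. It suffices to prove $u(x)\ge e^{-CI}$.

Suppose first that $\sum_ip_i\le L$. Take $A=D\setminus B_j$ in (11). The measure $H\omega_j$ is a probability measure, so Jensen's inequality gives $\omega_j(u)\ge e^{-CI}$ for all $j$. Now apply Lemma 8.

Otherwise, let $k$ be the first index with $\sum_{i<k}p_i>L$, and put $j=k+3$. Then $I_j\lesssim I$. For $t<c_0$, take $A=\{u<t\}\cap(B_0\setminus B_j)$. By (11), the probability of hitting $A$ before leaving $D$ is $\lesssim\epsilon:=I/\log(c_0/t)$. By (5) and Lemma 7,
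$$\gamma_l(\{u<t\}\cap S_l)\lesssim\epsilon\quad(k\le l\le k+2),\qquad\omega_k(\{u<t\})\lesssim\epsilon+e^{-cL}.$$
Apply Proposition 9 to $(t-u)_+$ at radius $2^{-k}r$. We get
$$t-u(x)\lesssim t\,\big(\epsilon^{1/2}+\epsilon+e^{-cL}\big).$$
Fix $L$ large. Then take $t\asymp e^{-CI}$ with $C$ large, chosen in the dense set of permitted values. This yields $u(x)\ge t/2$. ∎

## 7. Proof of Theorem 1

Let $0\le u\in\mathcal A$ be $\mathcal E'$-harmonic in an open set $U$. Let $o$ be a point at which Proposition 11 holds, and let $D_1=B(o,4R)\subset U$. Put $m=u(o)$. We prove
$$\operatorname*{ess\,sup}_{B(o,R)}u\lesssim m.\tag{12}$$

Define
$$Z(\rho)=m+\operatorname*{ess\,sup}_{B(o,\rho)}u+P_{B(o,\rho)}u(o).$$
Let $R\le\rho<\rho+4s\le2R$. Write $B^i=B(o,\rho+is)$ and $Z=Z(\rho+4s)$. Put $V=m^\theta Z^{1-\theta}$, where $\theta>0$ is a sufficiently small constant. Note that $m\le Z$, and that $P_{B^i}u(o)\le Z$ for $i\le4$. We show that $Z(\rho)\lesssim_{R/s}V$.

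*Step 1: an annulus.* Let $S=B^4\setminus B(o,R)$, $A_t=S\cap\{u>t\}$ and $\gamma=\gamma_{D_1}(A_t)$. By Lemma 4(c), $\gamma\lesssim1$.

The function $H=te_{A_t}$ is a comparison function in $D_1$. It satisfies $H(o)\asymp t\gamma$ and $g_{D_1}\mathcal E(H)=t^2\gamma$. Proposition 11 gives $m\gtrsim t\gamma^C$. Integrating over $0<t<Z$, we obtain
$$\int_Su\,d\gamma_{D_1}\lesssim V,\qquad\int_Su^2d\gamma_{D_1}\lesssim V^2.\tag{13}$$

*Step 2: the tails.* Let $i\in\{0,1,2\}$. Choose $\chi\in\mathcal F\cap C_c$ with $1_{B^{i+1}}\le\chi\le1_{B^{i+2}}$, and put $v=(1-\chi)u$. By (13) and Lemma 4(a),
$$P_{B^i}(\chi u)(o)\le\int_0^\infty e_{A_t}(o)\,dt\lesssim V .$$

The function $H=P_{B^i}v$ is a comparison function in $B^i$, with $H(o)\le Z$. By Lemmas 4(d) and 6(a),
$$g_{B^i}\,\mathcal E(H1_{B^i})\lesssim_{R/s}(P_{B^{i+1}}v(o))^2\le Z^2 .$$
Proposition 11 gives $m\gtrsim_{R/s}H(o)\,(H(o)/Z)^C$, so $H(o)\lesssim_{R/s}V$. Hence
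$$P_{B^i}u(o)\lesssim_{R/s}V\qquad(i=0,1,2).\tag{14}$$

*Step 3: the supremum.* By Lemma 6(b), (13) and (14),
$$\int_{B^1}u^2d\gamma_{B^2}\lesssim_{R/s}V^2 .$$
By Lemma 4(c), also $\int_{B^1}u\,d\gamma_{B^2}\lesssim_{R/s}V$.

Apply Proposition 9 at a.e. $x\in B^0$, with $r=s/8$. Its first term is $\lesssim_{R/s}V$ by Lemma 4(d). Its second term is at most
$$P_{B(x,r)}(u1_{B^1})(x)+P_{B^1}u(x).$$
The first summand is $\lesssim_{R/s}V$ by (F6) and Lemma 4(b). The second is $\lesssim_{R/s}V$ by (H) and (14).

Together with (14) for $i=0$, this proves
$$Z(\rho)\le(2R/s)^C\,m^\theta\,Z(\rho+4s)^{1-\theta}.$$
Iterate along $\rho_n=(2-2^{-n})R$. The values $Z(\rho_n)$ are bounded, and $\sum_nn(1-\theta)^n<\infty$. So $Z(R)\lesssim m$, which is (12).

*Conclusion.* Let $B=B(x_0,r)$, and let $u=P'_Bv$ with $0\le v\in\mathcal F\cap C_c$. Apply (12) with $R=r/5$ at a.e. $o\in B(x_0,r/20)$. This gives Harnack's inequality for $u$ on $B(x_0,r/20)$.

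It follows that the exit laws of $X'$ from $B$, averaged over any two subsets of $B(x_0,r/20)$ of positive measure, are comparable as measures. So the same inequality holds for $P'_Bv$ with any measurable $v\ge0$. Finally, a nonnegative function $u$ that is harmonic for $X'$ in $B(x_0,2r)$ equals $P'_Bu$ q.e. on $B$. This proves Theorem 1. ∎

## 8. Graphs and ultrametric spaces

Both proofs replace atoms by continuous pieces. The first uses the classical cable system, as in [BM]. The second uses the Cantor fibres of [M1].

**Proof of Corollary 2.** Replace each edge of the graph by a unit interval. Degrees are at most $1/p_0$, so the resulting space is proper and geodesic. On it, with length measure, take the closure of
$$\mathcal E(u)=\sum_{\text{edges }xy}c(x,y)\int_{xy}|u'|^2+\frac12\sum_{d(x,y)\ge2}c(x,y)(u(x)-u(y))^2$$
from the compactly supported Lipschitz functions.

Harmonic functions are affine on edges. At a vertex $x$ they satisfy
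$$\sum_{y\sim x}c(x,y)\,\partial_yu(x)+\sum_{d(x,y)\ge2}c(x,y)(u(y)-u(x))=0,$$
where $\partial_yu(x)$ is the slope toward $y$. So at large scales they are exactly the linear interpolations of harmonic functions of the walk, and the two Harnack inequalities are equivalent at those scales.

It remains to treat a ball $B(z,r)$ with $r\le1$, since intermediate radii follow by chaining. If $B(z,r/4)$ contains no vertex, then $u$ is nonnegative and affine there, and Harnack's inequality is immediate.

Otherwise, let $x$ be a vertex in $B(z,r/4)$. Let $u_y$ be the value of $u$ at distance $r/2$ from $x$ along the edge $xy$. The vertex equation and $u\ge0$ give $c(x,y)u_y\le c(x)u(x)$. Hence $u(x)/4\le u\le u(x)/p_0$ on $B(x,3r/8)$, which contains $B(z,r/8)$.

Thus $\mathcal E$ satisfies $\mathrm{EHI}(\infty)$. Apply Theorem 1 to the form built from $c'$, and restrict to the vertices. ∎

**Proof of Theorem 3.** The biasing of a binary tree used here goes back to Lyons [Ly].

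*The network.* Let $F_n$ be the tree of binary words of length at most $n^2$, with unit conductances. Let $T$ be the set of words whose length is a positive multiple of $n$ and whose last $n$ letters contain at least $0.55n$ ones. Let $f$ be the indicator of the union of $T$ and the set of leaves.

Add two vertices $a_n,b_n$. Join each leaf to $a_n$ with conductance $1$, and join each $x\in F_n$ to $b_n$ with conductance $\varepsilon_nf(x)$. Join $a_n$ to $a_{n+1}$ with conductance $1$. This defines $c$. To obtain $c'$, double the conductance of each edge from a word $x$ to the word $x1$.

Put $K_n=F_n\cup\{a_n,b_n\}$. Distinct points have distance $1$ if both lie in the same $F_n$, distance $2n$ if they otherwise both lie in $K_n$, and distance $2\max(m,n)+1$ if they lie in different sets $K_m,K_n$. This is an ultrametric. Its balls are the points, the sets $F_n$, the sets $K_n$, and the unions $K_1\cup\dots\cup K_n$.

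Every ball other than $F_n$ can be left through only one of its vertices. Its exit law therefore does not depend on the starting point.

Let $G,G'$ be the Green functions on $F_n$ for $c,c'$, with $b_n$ removed and killing at $a_n$. Choose $\varepsilon_n$ so small that the probabilities of leaving $F_n$ at $b_n$ are at most $1/2$, and are within a factor $2$ of $\varepsilon_nGf$ and $\varepsilon_nG'f$ respectively.

*EHI holds for $c$.* The resistance from any vertex to $a_n$ through its own subtree is $1$. So the walk reaches the parent of its starting point with probability $1/2$. By symmetry of $G$, it follows that $G(x,y)\le2^{-|x-y|}$, where $|x-y|$ is the tree distance.

For any $z$, the sum of $2^{-|z-y|}$ over the descendants $y\in T$ of $z$ is the expected number of points of $T$ on a uniform ray from $z$. By Hoeffding's inequality, it is at most $1+ne^{-n/200}$. The corresponding sum over leaves is $1$. Summing over the ancestors $z$ of $x$ gives $Gf\le C$. Also $Gf\ge G1_{\text{leaves}}=1$. So the exit laws from $F_n$ are uniformly comparable.

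*EHI fails for $c'$.* The resistance $\varrho$ from a vertex through its subtree depends only on its depth, and $\varrho\le1$. The current from the root therefore splits at each vertex in the ratio $(1+\varrho):(\frac12+\varrho)\ge4:3$, in favour of the letter $1$. So the letters of the exit leaf are independent, and each equals $1$ with probability at least $4/7>0.55$.

The walk visits every ancestor of its exit leaf, and $G'(y,y)\ge1/5$. Hence $G'f(\text{root})\ge n/10$ for large $n$. On the other hand,
$$\sum_{\text{leaves}}G'f=\sum_{F_n}f\le2\cdot\#\{\text{leaves}\},$$
so $G'f\le2$ at some leaf. For any fixed $\delta_0$ and large $n$, we have $B(x,n)=B(x,\delta_0n)=F_n$ when $x\in F_n$. Thus EHI fails for $c'$.

*Removing the atoms.* Following [M1, §3], replace each vertex $x$ by $\{x\}\times\{0,1\}^{\mathbb N}$ with the coin-tossing measure. Two points of one fibre that first differ at index $m$ have distance $2^{-m}$ and jump kernel $4^m$. Between different fibres, keep the distance and use the kernel $c$, or $c'$.

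The resulting space is proper, ultrametric and without atoms. The locally constant functions of compact support form a core for both forms.

For a ball inside one fibre, the jump rates to the complement do not depend on the starting point, so neither does the exit law. Every other ball is a union of fibres. Its exit law is that of the walk, with a uniform fibre coordinate. Hence EHI holds for the first form and fails for the second. ∎
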